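# Random triangulations of planar point sets: The flip walk can be exponentially slow

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the *flip walk* on the triangulations of a set of $n$ points in the plane, which repeatedly picks a random edge and flips it if possible. The walk converges to the uniform distribution, and for points in convex position it does so in polynomial time. We show that this fails in general. There are point sets in general position on which the mixing time is $\exp(\Omega(n))$, and this is optimal up to the constant in the exponent. The slowdown occurs from almost every initial triangulation. It persists for bistellar flips, for simultaneous flips, and for any dynamics that replaces at most a small constant fraction of the edges in a step. It already occurs for points on two parallel lines together with two further points. The proof adapts a bottleneck found by Caputo, Martinelli, Sinclair and Stauffer for lattice triangulations biased toward long edges, with entropy taking the place of the bias.

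## 1. Introduction

### 1.1. Background

Let $P$ be a set of $n$ points in $\mathbb R^2$, and let $\Omega(P)$ be the set of triangulations of $P$ that use all the points. If an edge is the diagonal of a convex quadrilateral formed by two triangles, it can be *flipped* to the other diagonal. Lawson [13] showed that these moves connect $\Omega(P)$, and the resulting *flip graph* is one of the basic objects of computational geometry [7, 11, 21].

How can one generate a uniformly random triangulation of $P$? The natural method is to flip random edges. This *flip walk* converges to the uniform distribution, and its usefulness depends on its *mixing time*, the number of steps needed to come close to that distribution. For points in convex position, the mixing time was shown to be polynomial in the 1990s by Molloy, Reed and Steiger [17] and by McShine and Tetali [16]. It is also polynomial for points on two parallel lines, where triangulations are lattice paths [22]. This leaves the following question.

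**Question 1.1.** Is the mixing time of the flip walk bounded by a polynomial in $n$ for every planar point set?

To our knowledge, no superpolynomial lower bound was known for any point set. The usual obstructions are absent: the flip graph has diameter $O(n^2)$ [11], and in general position it is highly connected [21].

Exponential lower bounds are known for a *weighted* version of the walk. Caputo, Martinelli, Sinclair and Stauffer [5] give a triangulation $\sigma$ of a lattice rectangle the weight $\lambda^{|\sigma|}$, where $|\sigma|$ is its total edge length. They prove slow mixing for every $\lambda>1$. Their idea is that long edges have an orientation, positive or negative, which is hard to reverse. A reversal must pass through a triangulation in which some layer has lost its long edges, and by encoding the layer as a lattice path they show that such triangulations are rare. It is the bias $\lambda>1$ that makes them rare, so the argument gives nothing for the uniform distribution. Our goal is to make this idea work without a bias.

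### 1.2. Contributions

Our main result answers Question 1.1 in the negative and determines the worst-case mixing time up to a constant in the exponent.

**Theorem 1.2.** *The largest mixing time of the flip walk, over all sets of $n$ points in general position in the plane, is $\exp(\Theta(n))$.*

The point sets in the lower bound are explicit and have integer coordinates of size $O(n^3)$. They have at most three convex layers, so their triangulations can be counted exactly in polynomial time [2]. Thus the slowdown does not reflect any difficulty in counting their triangulations.

These sets are small perturbations of subsets of a lattice rectangle of height two. For the unperturbed sets we obtain sharper bounds.

**Theorem 1.3.** *For all large $n$ there is an $n$-point set $P\subset\mathbb Z\times\{0,1,2\}$, with only two points in the bottom row, on which the flip walk has mixing time at least $e^{n/125}$. Moreover, for every $\delta>0$ and all large $n$ there is such a set on which the mixing time is at least $|\Omega(P)|^{1/2-\delta}$.*

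If the two bottom points are deleted, the mixing time drops to $O(n^3\log n)$ [22].

One might hope to avoid the problem by a better starting point or by larger moves. Our last result shows the limits of both. Call a move *$m$-local* if each new edge crosses at most $m$ old edges. Edge flips, simultaneous flips, and insertions and deletions of vertices are all $1$-local. Any move that replaces at most $m$ edges is $m$-local.

**Theorem 1.4.** *There is $c>0$ such that, on the point sets of Theorem 1.2, every Markov chain with uniform stationary distribution and $cn$-local moves needs more than $e^{cn}$ steps to mix, from all but an $e^{-cn}$ fraction of initial states. The same holds on the space of triangulations that may omit points.*

For the unperturbed sets we may also restrict to regular triangulations. It follows that the graph of the secondary polytope of a planar point set can have exponentially small expansion (Corollary 5.3).

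The construction has a dense top row, a sparse middle row of $k$ points, and two bottom points. Each bottom point can send long edges to the top row through the gaps of the middle row. These edges are positively oriented for one bottom point and negatively oriented for the other, and edges of the two kinds cross.

As in [5], we encode the layer below the top row as a lattice path. The new observation is that each gap used by long edges adds one step to this path. If the top row is about $L$ times denser than the middle row, the position of the extra step can be chosen in about $L$ ways. Hence $L$ acts like the bias $\lambda$. Once $L$ is a large constant, a gain of $L^k$ outweighs a crude bound of the form $C^k$ on all remaining choices.

### 1.3. Related work

For convex position, the bounds of [16, 17] were improved to $\widetilde O(n^3)$ by Eppstein and Frishberg [9], and recently to $\widetilde O(n^2)$ by Alev, Frishberg, Sarantis and Tetali [1]. The lower bound in that case is $\Omega(n^{3/2})$ [17].

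Random flips on lattice triangulations were used experimentally by Kaibel and Ziegler [12]. Rigorous results for the weighted model appear in [5, 6, 20], and for weighted rectangular dissections in [4]. The exponential lower bounds in this line of work all require a bias. Our results do not decide whether the unweighted walk on a full lattice rectangle mixes rapidly.

A set of $n$ points in general position has at most $30^n$ triangulations [19]. They can be counted exactly in time $n^{O(\sqrt n)}$ [15], and approximately, within a subexponential factor, in subexponential time [3]. See [18] for a recent discussion.

Besides [5], two earlier ideas are close to ours. Eppstein [8], in proving that counting triangulations of polygons with holes is #P-hard, builds narrow tubes that have many more triangulations when they are traversed end to end. Two crossing tubes cannot both be traversed. In that setting the boundary of the polygon excludes unwanted edges, whereas in a point set all edges must be accounted for. Second, we pass to general position by bending a row inward so that its edges remain unavoidable, as in the double chain [10, 11].

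## 2. The model

### 2.1. Triangulations and flips

Let $P\subset\mathbb R^2$ be finite and not contained in a line. It is in *general position* if no three of its points are collinear. Two segments *cross* if their relative interiors meet in exactly one point.

Let $V\subseteq P$ contain the vertices of the convex hull of $P$. A *triangulation* with vertex set $V$ is a maximal set of pairwise noncrossing segments that join points of $V$ and have no point of $V$ in their interiors. It is *full* if $V=P$. It is *regular* if it is the projection of the lower convex hull of some lifting of $P$ to $\mathbb R^3$.

An unused point is *inserted* by joining it to the vertices of the triangle or triangles that contain it. Insertion preserves regularity, since the new point can be placed slightly below the lifted surface. Edge flips, insertions and their inverses are the *bistellar flips*. The *secondary polytope* of $P$ has the regular triangulations as its vertices, and each of its edges is a bistellar flip [7].

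### 2.2. The dynamics

The *flip walk* on the full triangulations of $P$ chooses an edge uniformly at random and, if that edge is flippable, flips it with probability $1/2$. All full triangulations have the same number of edges. Hence the transition matrix is symmetric and the uniform distribution is stationary.

For any Markov chain $p$ on a finite set $\Omega$ with uniform stationary distribution $\mu$, we put
$$T_{\rm mix}=\inf\Big\{t:\ \max_{\sigma\in\Omega}\|p^t(\sigma,\cdot)-\mu\|\le 1/4\Big\},$$
where $\|\cdot\|$ is total variation distance. A chain on triangulations is *$m$-local* if, whenever $p(\sigma,\tau)>0$, every edge of $\tau$ crosses at most $m$ edges of $\sigma$. We do not assume reversibility.

### 2.3. The point sets

Fix integers $k,L\ge3$ and put $R=4kL$. The *bottom points* and *middle points* are
$$b^+=(-2kL,0),\qquad b^-=(2kL,0),\qquad p_i=\big((2i-k-1)L,\,1\big)\quad(1\le i\le k).$$
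Together we call them the *lower points*. The ray from $b^+$ through $p_i$ meets the line $y=2$ at abscissa
$$s_i=(4i-2)L,$$
and the ray from $b^-$ through $p_i$ meets it at abscissa $-s_{k+1-i}$.

The *top points* $t_1,\dots,t_N$, listed from left to right, are the points $(x,2)$ with $x\in X$. Here $X$ consists of the $R$ odd integers in $(-R,R)$, together with at most $4L$ even integers from the same interval. The even integers only serve to adjust the number of points. We choose them symmetric about $0$ and different from all $\pm s_i$. Any number of them from $0$ to $4L$ can be chosen in this way. Thus
$$N\le4L(k+1).\tag{1}$$

Call the resulting set $P_0$. It has $n=N+k+2$ points. For fixed $L$, every large $n$ is obtained by taking $k=\lfloor (n-2)/(4L+1)\rfloor$.

```
y = 2   t_1 . . . . . . . . . . . . . . . . . . . . . . . t_N
y = 1                     p_1   p_2  ...  p_k
y = 0               b+                           b-
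```

For $0\le\varepsilon\le\varepsilon_0:=1/(8R^3)$, let $P_\varepsilon$ be obtained by moving each top or middle point $(x,y)$ to $(x,y+\varepsilon x^2)$. We keep the names of the points and rows. We call $P_0$ the *flat* set and $P_{\varepsilon_0}$ the *curved* set. After a vertical stretch by $8R^3$, the curved set has integer coordinates of size $O(n^3)$.

From now on, $\Omega$ denotes any one of the following state spaces:

- the full triangulations of the flat set or of the curved set;
- all triangulations of the flat set or of the curved set;
- the regular full triangulations, or all regular triangulations, of the flat set.

Each of them is invariant under the reflection $x\mapsto-x$.

## 3. Structural properties

### 3.1. The effect of the perturbation

We first check that bending the rows changes only the relations within a row.

**Lemma 3.1.** *Let $0\le\varepsilon\le\varepsilon_0$.*

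*(a) Three points that are not all in one row are not collinear in $P_\varepsilon$, and they have the same orientation as in $P_0$.*

*(b) A segment between two top points crosses no segment that has a lower point as an endpoint.*

*(c) If $\varepsilon>0$, then $P_\varepsilon$ is in general position and has at most three convex layers.*

*Proof.* (a) In $P_0$, such a triple could be collinear only if it had one point in each row. The top point would then have abscissa $\pm s_i$ for some $i$, which we excluded. So the orientation determinant is a nonzero integer. The perturbation changes it by at most $3\cdot2R\cdot\varepsilon R^2<1$.

(b) This is clear for $\varepsilon=0$, so let $\varepsilon>0$ and let $t,t'$ be top points. By (a), all lower points lie below the line $tt'$. A segment from a lower point $u$ that crosses $tt'$ must therefore end at a top point $t''$ above this line. Since the top row lies on a convex parabola, $t''$ is to the left of both $t$ and $t'$ or to the right of both. By (a), $t$ and $t'$ then lie on the same side of the line $ut''$, so there is no crossing.

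(c) The top and middle rows lie on parabolas, so general position follows from (a). The first layer is $\{b^+,b^-,t_1,t_N\}$. The line through two consecutive middle points has all other middle points and all top points above it, so the second layer contains the middle row. The remaining points are in convex position. ∎

### 3.2. The lattice path of a triangulation

Fix $\sigma\in\Omega$, and let $S$ be the set of its top vertices. We call an edge between a top point and a lower point a *rung*. The rungs are exactly the edges that meet the line $y=3/2$, and we order them from left to right along this line. The first rung is the hull edge $b^+t_1$, and the last is the hull edge $b^-t_N$.

Two consecutive rungs are sides of one triangle, so they share an endpoint. If they share the lower endpoint, we say that they form a *top step*. Otherwise they form a *lower step*.

In a top step, the top endpoint advances to the next point of $S$. Indeed, by Lemma 3.1(a) and the convexity of the top row, a skipped vertex would lie in the triangle. So there are exactly $|S|-1$ top steps, and consecutive points of $S$ are joined by edges of $\sigma$.

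In the curved set with $|S|\ge3$, these edges and the hull edge $t_1t_N$ bound a convex polygon, which we call the *pocket*. Let $K(S)$ be the number of triangulations of the pocket. We put $K(S)=1$ if $|S|=2$ or if the set is flat. Note that $K(S)$ is nondecreasing in $S$.

Now list the lower endpoints of the rungs in order, merging consecutive repetitions. This gives a sequence
$$w_0=b^+,\ w_1,\ \dots,\ w_\ell=b^-,$$
where $\ell=\ell(\sigma)$ is the number of lower steps. We call it the *itinerary* of $\sigma$, and we call its terms *visits*. The order in which top and lower steps occur is a lattice path with $|S|-1$ steps of one kind and $\ell$ of the other. The set $S$, the itinerary and the lattice path determine all the rungs, and we have proved the following.

**Proposition 3.2.** *A triangulation is determined by its set $S$ of top vertices, its triangulation of the pocket, its itinerary, its lattice path, and its edges between lower points.*

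### 3.3. Positive and negative edges

Call a rung *positive* if it joins $b^+$ to a top point with $x>0$, and *negative* if it joins $b^-$ to a top point with $x<0$. Every positive rung crosses every negative rung. This is clear in the flat set, and it carries over to the curved set by Lemma 3.1(a). So a triangulation contains at most one of the two kinds, and we define
$$\phi(\sigma)=\#\{\text{positive rungs of }\sigma\}-\#\{\text{negative rungs of }\sigma\}.$$

The next lemma is the key step. It says that a triangulation can have a long itinerary only if it has many rungs of one orientation.

**Lemma 3.3.** *In the itinerary of any $\sigma\in\Omega$:*

*(a) the middle points are visited from left to right, each at most once;*

*(b) all visits to $b^+$ precede all visits to $b^-$;*

*(c) there are at most $2+|\phi(\sigma)|$ visits to bottom points.*

*Consequently $\ell(\sigma)\le k+1+|\phi(\sigma)|$, and also $\ell(\sigma)\le2k+1$.*

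*Proof.* Let $\varepsilon$ decrease to $0$. By Lemma 3.1(a), the rungs never cross or overlap during this motion, so their order does not change. We may therefore argue in the flat set.

There, the points at which successive rungs meet the line $y=1$ move weakly to the right. No rung from a bottom point passes through a middle point, so (a) follows. The rungs from bottom points span the whole strip $0\le y\le2$ without crossing. Their endpoints on $y=0$ thus also move weakly to the right, which gives (b).

Consider a visit to $b^+$ other than $w_0$. By (b), the preceding visit is to a middle point $p_i$. The rungs of our visit therefore pass to the right of $p_i$, and they end at abscissas greater than $s_i>0$. So they are positive. Symmetrically, the rungs of any visit to $b^-$ other than $w_\ell$ are negative. Different visits have different rungs, and (c) follows.

The first bound on $\ell$ follows from (a) and (c). For the second, note that the middle visits cut the itinerary into at most $k+1$ intervals. By (b), each interval contains at most one bottom visit, except that one interval may contain two. Hence $\ell+1\le 2k+2$. ∎

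## 4. Counting estimates

We now compare the size of $\Omega$ with that of
$$D_m=\{\sigma\in\Omega:\ |\phi(\sigma)|\le m\}.$$
The top row contributes the same factor to both. Define
$$W=\sum_S K(S),$$
where $S$ ranges over the possible sets of top vertices. Thus $S$ is the whole row if $\Omega$ consists of full triangulations, and otherwise it is any subset of the row containing $t_1$ and $t_N$.

### 4.1. Triangulations with many long edges

**Lemma 4.1.** *We have $|\Omega|\ge(L/2)^{2k}\,W$. If $\Omega$ consists of full triangulations, then $|\Omega|\ge L^{2k}\,W$.*

*Proof.* For each $i$, choose a top point $l_i$ with odd abscissa in $(s_i-2L,s_i)$ and a top point $r_i$ with odd abscissa in $(s_i,s_i+2L)$. These $2k$ intervals are disjoint subintervals of $(0,R)$, and there are $L^{2k}$ choices in all. The triangles $b^+l_ir_i$ have disjoint interiors, and $p_i$ lies in the interior of the $i$th.

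Let $S$ be a possible set of top vertices containing all the chosen points. In the flat set, start from the triangulation of the four hull vertices that has the diagonal $b^+t_N$, and perform the following insertions.

1. Insert the remaining points of $S$ that do not lie strictly between $l_i$ and $r_i$ for any $i$. Each is joined to $b^+$.
2. Insert each $p_i$ into the triangle $b^+l_ir_i$.
3. Insert the points of $S$ strictly between $l_i$ and $r_i$. Each is joined to $p_i$.

The result is a regular triangulation, and it is full when $S$ is the whole row.

In the curved set, take the same edges. None of them joins two middle points, so by Lemma 3.1(a,b) they are noncrossing and compatible with each of the $K(S)$ triangulations of the pocket. Add any one of the latter, and complete to a triangulation on the same vertices if necessary.

In both cases, the edges $b^+l_i$ and $b^+r_i$ ensure that $l_i$ and $r_i$ are the first and last top neighbors of $p_i$. So different choices give different triangulations. This proves the claim for full triangulations.

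In general, fix the set $J$ of the $2k$ chosen points. The map $S\mapsto S\cup J$ is at most $2^{2k}$-to-one and does not decrease $K$. Hence $\sum_{S\supseteq J}K(S)\ge2^{-2k}W$, and we sum over the $L^{2k}$ choices of $J$. ∎

### 4.2. The bottleneck

We will use the following bound on the number of lattice paths. If $\ell\le h$ and $h\ge k+1$, then by (1) and $L\ge3$,
$$\binom{|S|-1+\ell}{\ell}\le\binom{N+h}{h}\le\big(e(4L+1)\big)^h\le(12L)^h.\tag{2}$$

**Lemma 4.2.** *For every integer $m\ge0$,*
$$\mu(D_m)\le4\,\Big(\frac{2^{15}}{L}\Big)^{k}(12L)^{m+1}.$$

*Proof.* We count the data in Proposition 3.2. The set $S$ and the triangulation of the pocket contribute the factor $W$.

To specify the itinerary, choose the middle points that are visited. These cut the itinerary into at most $k+1$ intervals. By Lemma 3.3, each interval is empty or equals $(b^+)$, $(b^-)$ or $(b^+,b^-)$. So there are at most $2^k4^{k+1}$ itineraries.

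The edge $b^+b^-$ is always present, and there are at most $4^k$ choices for the edges between bottom and middle points. The edges between middle points form a noncrossing graph on $k$ points in convex position. In the flat case they do not overlap, so they too are noncrossing when drawn on a parabola. Such a graph is a subgraph of one of at most $4^k$ triangulations of a $k$-gon, each with fewer than $2k$ edges. This gives at most $16^k$ choices.

Finally, for $\sigma\in D_m$ we have $\ell\le k+m+1$ by Lemma 3.3. So by (2) there are at most $(12L)^{k+m+1}$ lattice paths. Altogether,
$$|D_m|\le4\cdot512^k\,(12L)^{k+m+1}\,W.$$
Divide by the bound in Lemma 4.1 and use $512\cdot12\cdot4\le2^{15}$. ∎

For full triangulations of the flat set, most of these choices disappear.

**Lemma 4.3.** *Let $\Omega$ be the set of full triangulations of $P_0$. Then*
$$|D_1|\le k(2k+3)\big(e(4L+1)\big)^{k+2},\qquad |\Omega|\le k\,4^{k+1}(12L)^{2k+1}.$$

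*Proof.* Every middle point is an interior vertex, so it has an edge going strictly upward, which is a rung. Thus all middle points are visited, and there are at most $4^{k+1}$ itineraries. For $\sigma\in D_1$ there is at most one bottom visit besides $w_0$ and $w_\ell$, which leaves at most $2k+3$ itineraries.

Given the rungs, we claim that there are at most $k$ choices for the edges between lower points. Let $j$ be the largest index such that $b^+p_j\in\sigma$, with $j=1$ if there is none. Then $b^-$ is joined only to middle points $p_i$ with $i\ge j$. Hence every edge of $\sigma$ between lower points belongs to the list
$$b^+b^-,\qquad p_ip_{i+1}\ (1\le i<k),\qquad b^+p_i\ (i\le j),\qquad b^-p_i\ (i\ge j).$$
These segments are pairwise noncrossing. By maximality, $\sigma$ contains exactly those that cross no rung. So $j$ determines them, as claimed.

It remains to apply (2), with $h=k+2$ for $D_1$ and with $h=2k+1$ for $\Omega$. ∎

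## 5. Lower bounds on the mixing time

As in [5, Section 6], the lower bounds express the fact that the orientation of the long edges takes a long time to change. Put
$$A^+=\{\phi>m\},\qquad A^-=\{\phi<-m\}.$$
The reflection $x\mapsto-x$ exchanges these two sets, so
$$\mu(A^+)=\mu(A^-)=\tfrac12\big(1-\mu(D_m)\big).$$

**Lemma 5.1.** *An $m$-local chain on $\Omega$ has no transitions between $A^+$ and $A^-$. If its stationary distribution is uniform and $\mu(D_m)\le1/4$, then*
$$T_{\rm mix}\ge\frac1{22\,\mu(D_m)}.$$

*Proof.* A negative rung crosses more than $m$ edges of any $\sigma\in A^+$, so it cannot appear in one step from $\sigma$. The same holds with the signs exchanged. This proves the first claim.

Start the chain from $\mu$ conditioned on $A^+$. Its distribution at any time is at most $\mu/\mu(A^+)$ pointwise. To be in $A^-$ at time $t$, it must have visited $D_m$ at one of the times $1,\dots,t$. This has probability at most $t\mu(D_m)/\mu(A^+)$.

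At time $t=T_{\rm mix}$, however, the chain is in $A^-$ with probability at least $\mu(A^-)-1/4\ge1/8$. Since $\mu(A^+)\ge3/8$, we obtain $T_{\rm mix}\ge3/(64\mu(D_m))$. ∎

### 5.1. Local dynamics

The following theorem, applied to the curved set, gives Theorem 1.4 and the lower bound in Theorem 1.2.

**Theorem 5.2.** *Let $L=2^{24}$ and $c=2^{-30}$, and let $n$ be sufficiently large. Let $\Omega$ be any of the state spaces of Section 2.3, and let $p$ be a $cn$-local Markov chain on $\Omega$ with uniform stationary distribution. Then for all but an $e^{-cn}$ fraction of the states $\sigma$,*
$$\|p^t(\sigma,\cdot)-\mu\|\ge\tfrac12-e^{-cn}\qquad\text{for all }t\le e^{cn}.$$

*Proof.* Take $m=\lfloor cn\rfloor$. For large $n$ we have $k\ge n/2^{27}=8cn$, so $m+1\le k/4$. Since $12L\le2^{28}$, Lemma 4.2 gives
$$\mu(D_m)\le4\cdot2^{-9k}\cdot2^{7k}=4\cdot4^{-k}\le4e^{-11cn}.\tag{3}$$

Let $g(\sigma)$ be the probability that the chain started at $\sigma$ is in $D_m$ at some time $0\le t\le e^{cn}$. By stationarity and a union bound, the average of $g$ is at most $2e^{cn}\mu(D_m)\le8e^{-10cn}$. By Markov's inequality, $g(\sigma)\le e^{-cn}$ for all but an $e^{-cn}$ fraction of the states.

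Such a state lies in $A^+$ or $A^-$, say in $A^+$. By Lemma 5.1, the chain started there stays in $A^+$ up to time $e^{cn}$ with probability at least $1-e^{-cn}$. Since $\mu(A^+)\le1/2$, the claim follows. ∎

The same estimate describes the flip graphs themselves.

**Corollary 5.3.** *For all large $n$, each of the following graphs can be split into two equal parts, with no edges between them, by deleting at most an $e^{-cn}$ fraction of its vertices:*

*(a) the edge flip graph of the curved set;*

*(b) the bistellar flip graph of the curved set;*

*(c) the graph of the secondary polytope of the flat set.*

*Proof.* All edges of these graphs are $1$-local moves. Delete $D_m$ with $m=\lfloor cn\rfloor$, and apply (3) and the first part of Lemma 5.1. ∎

*Note:* We have made no attempt to optimize $c$. The large value of $L$ comes mostly from the crude constant $512$ in the proof of Lemma 4.2.

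### 5.2. The case of three rows

*Proof of Theorem 1.3.* Let $\Omega$ be the set of full triangulations of $P_0$, so that $W=1$. Fix $L$ and let $n\to\infty$. By Lemmas 4.1 and 4.3,
$$\mu(D_1)\le O(k^2)\,\Big(\frac{e(4L+1)}{L^2}\Big)^k.$$
The flip walk is $1$-local. So whenever $L^2>e(4L+1)$, Lemma 5.1 yields
$$\log T_{\rm mix}\ge k\log\frac{L^2}{e(4L+1)}-O(\log k).\tag{4}$$

For $L=32$ we have $k=n/129-O(1)$, and the logarithm in (4) is $\log(1024/(129e))>1.07$. Since $1.07/129>1/125$, the first claim follows.

For the second claim, (4) and Lemma 4.3 give
$$\log T_{\rm mix}\ge k\log(L/12)-O(\log k),\qquad \log|\Omega|\le2k\log(24L)+O(\log k).$$
It suffices to choose $L$ so large that $\log(L/12)>(1-2\delta)\log(24L)$. ∎

## 6. An upper bound on the mixing time

It remains to prove the upper bound in Theorem 1.2, which follows from standard arguments.

**Proposition 6.1.** *For every set $P$ of $n$ points in general position, the flip walk satisfies*
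$$T_{\rm mix}=O\big(n^4\,|\Omega(P)|\big)=O(n^4\,30^n).$$

*Proof.* The flip graph has diameter $d=O(n^2)$ [11, 13]. For a function $f$ on $\Omega(P)$, let $Q(f)$ be the sum of $(f(\sigma)-f(\tau))^2$ over the edges $\{\sigma,\tau\}$ of the flip graph. The Cauchy–Schwarz inequality along shortest paths gives $\mathrm{Var}_\mu(f)\le\frac d2Q(f)$.

Every possible flip has probability at least $1/(6n)$, so the Dirichlet form of $f$ is at least $Q(f)/(6n|\Omega(P)|)$. Hence the spectral gap $\gamma$ satisfies $\gamma^{-1}\le3nd\,|\Omega(P)|$.

The walk is lazy and reversible, so $T_{\rm mix}\le\lceil\gamma^{-1}\log(4|\Omega(P)|)\rceil$ [14, Chapter 12]. Finally, $|\Omega(P)|\le30^n$ by [19]. ∎

## 7. Future work

Since rapid mixing fails in general, it is natural to ask where it holds.

1. The flip walk mixes rapidly on point sets with one convex layer, and it can be exponentially slow with three. What happens with two?
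2. Our examples combine rows of very different densities. Is the mixing time polynomial for evenly spread sets, such as $n$ random points in a square? The case of a full lattice rectangle, raised in [5], also remains open.
3. Theorem 1.3 gives mixing time $|\Omega(P)|^{1/2-\delta}$, while the argument of Proposition 6.1 allows $|\Omega(P)|$ up to polynomial factors. What is the best exponent?
4. Does the same construction give a bottleneck for local dynamics on other noncrossing structures, such as spanning trees or pointed pseudo-triangulations? There the pocket no longer contributes an independent factor, so Section 4 would need new estimates.

## References

[1] V. L. Alev, D. Frishberg, M. Sarantis and P. Tetali (2026). Faster mixing for triangulations via transport flows. arXiv:2605.02067.

[2] V. Alvarez, K. Bringmann, R. Curticapean and S. Ray (2015). Counting triangulations and other crossing-free structures via onion layers. *Discrete Comput. Geom.* **53**.

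[3] V. Alvarez, K. Bringmann, S. Ray and R. Seidel (2015). Counting triangulations and other crossing-free structures approximately. *Comput. Geom.* **48**.

[4] S. Cannon, S. Miracle and D. Randall (2018). Phase transitions in random dyadic tilings and rectangular dissections. *SIAM J. Discrete Math.* **32**.

[5] P. Caputo, F. Martinelli, A. Sinclair and A. Stauffer (2015). Random lattice triangulations: Structure and algorithms. *Ann. Appl. Probab.* **25** 1650–1685.

[6] P. Caputo, F. Martinelli, A. Sinclair and A. Stauffer (2016). Dynamics of lattice triangulations on thin rectangles. *Electron. J. Probab.* **21**.

[7] J. A. De Loera, J. Rambau and F. Santos (2010). *Triangulations: Structures for Algorithms and Applications.* Springer.

[8] D. Eppstein (2020). Counting polygon triangulations is hard. *Discrete Comput. Geom.* **64**.

[9] D. Eppstein and D. Frishberg (2023). Improved mixing for the convex polygon triangulation flip walk. In *Proc. ICALP 2023*.

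[10] A. García, M. Noy and J. Tejel (2000). Lower bounds on the number of crossing-free subgraphs of $K_N$. *Comput. Geom.* **16**.

[11] F. Hurtado, M. Noy and J. Urrutia (1999). Flipping edges in triangulations. *Discrete Comput. Geom.* **22**.

[12] V. Kaibel and G. M. Ziegler (2003). Counting lattice triangulations. In *Surveys in Combinatorics 2003*. Cambridge Univ. Press.

[13] C. L. Lawson (1972). Transforming triangulations. *Discrete Math.* **3**.

[14] D. A. Levin and Y. Peres (2017). *Markov Chains and Mixing Times*, 2nd ed. Amer. Math. Soc.

[15] D. Marx and T. Miltzow (2016). Peeling and nibbling the cactus: Subexponential-time algorithms for counting triangulations and related problems. In *Proc. SoCG 2016*.

[16] L. McShine and P. Tetali (1999). On the mixing time of the triangulation walk and other Catalan structures. In *Randomization Methods in Algorithm Design*, DIMACS Series **43**.

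[17] M. Molloy, B. Reed and W. Steiger (1999). On the mixing rate of the triangulation walk. In *Randomization Methods in Algorithm Design*, DIMACS Series **43**.

[18] G. Rote (2026). Estimating the number of nodes and paths in a DAG by following a random path. arXiv:2610.38586.

[19] M. Sharir and A. Sheffer (2011). Counting triangulations of planar point sets. *Electron. J. Combin.* **18**.

[20] A. Stauffer (2017). A Lyapunov function for Glauber dynamics on lattice triangulations. *Probab. Theory Related Fields* **169**.

[21] U. Wagner and E. Welzl (2022). Connectivity of triangulation flip graphs in the plane. *Discrete Comput. Geom.* **68**.

[22] D. B. Wilson (2004). Mixing times of lozenge tiling and card shuffling Markov chains. *Ann. Appl. Probab.* **14**.
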